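# Boundary value problems and elliptic measure for media with no fixed period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^2$ Dirichlet, regularity and Neumann estimates in Lipschitz domains for symmetric elliptic systems with multiscale or quasiperiodic coefficients. The estimates are uniform in the frequencies, with no scale separation and no Diophantine condition. We also show that the Fefferman–Kenig–Pipher perturbation theorem holds when only the local solutions of two operators are close, and not their coefficients. As a consequence, the power decay of the relative period required by David, Gloria, Qi and Mayboroda can be replaced by a Carleson summability condition.

## 1. Results

Let $L_A=-\operatorname{div}(A\nabla)$ act on $\mathbb R^N$-valued functions of $d\ge2$ variables. All coefficient fields are measurable, with values in
$$\mathcal M=\{A:\ Ap\cdot p\ge\lambda\max(|p|^2,|Ap|^2)\ \text{ for all }p\in\mathbb R^{N\times d}\}.$$
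This is the usual strong ellipticity. The class $\mathcal M$ is convex and is stable under transposition and periodic homogenization.

We write $\|g\|_E=\|g\|_{L^2(E)}$ and $[g]_E=|E|^{-1/2}\|g\|_E$. For a domain $\Omega$, $\delta$ is the distance to $\partial\Omega$, $\sigma$ is surface measure, and $\mathcal N$ is the nontangential maximal function.

### 1.1. Lipschitz domains

Consider
$$A(x)=F(k_1x,\dots,k_nx),\qquad k_1,\dots,k_n\in\mathbb R.\tag{1.1}$$
Here $F$ is $\mathbb Z^d$-periodic in each variable, and $|F(y)-F(y')|\le\mu(\max_i|y_i-y_i'|)$ with $\mu$ nondecreasing. This class contains all multiscale fields $F(x/\varepsilon_1,\dots,x/\varepsilon_n)$. It also contains all quasiperiodic fields: take the $k_i$ to be the entries of the frequency matrix [NZ].

The best previous results are as follows.

- Kenig and Shen [KS1, KS2] proved the uniform $L^2$ estimates in Lipschitz domains for one periodic scale. See also [S1], and [SZ] for large-scale versions with rough periodic coefficients.
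- For almost periodic coefficients, Zhuge [Z] proved Rellich estimates in boundary layers thicker than the homogenization error. These give the full estimate when that error is $O(\varepsilon)$. For quasiperiodic fields this rate is available under Diophantine and smoothness conditions, and it fails in general.
- For arbitrary $k_i$ and Hölder $F$, Niu and Zhuge [NZ] proved uniform $W^{1,p}$ estimates in $C^1$ domains. Niu, Wang, Xu and Zhuge [NWXZ] recently proved the uniform Lipschitz estimate. That estimate cannot hold up to a Lipschitz boundary.

To my knowledge, the $L^2$ theory in Lipschitz domains was open already for two arbitrary scales.

**Theorem 1.** *Let $\Omega$ be a bounded Lipschitz domain with connected boundary. Let $A$ be as in (1.1), with $F=F^T$ and $\int_0^1\mu(t)\,dt/t<\infty$. Every weak solution $u\in H^1(\Omega)$ of $L_Au=0$ satisfies*
$$\|\mathcal N(u)\|_{\partial\Omega}\le C\|u\|_{\partial\Omega},$$
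$$\|\mathcal N(\nabla u)\|_{\partial\Omega}+\|\nabla_{\tan}u\|_{\partial\Omega}+\|\partial_\nu u\|_{\partial\Omega}\le C\min\big(\|\nabla_{\tan}u\|_{\partial\Omega},\ \|\partial_\nu u\|_{\partial\Omega}\big),$$
*where $\partial_\nu$ is the conormal derivative. The constant depends only on $\Omega,N,n,\lambda,\mu$, and not on $k_1,\dots,k_n$.*

### 1.2. Elliptic measure

In this subsection $N=1$, $d\ge3$, and no symmetry is assumed. The domain $\Omega$ is a *1-sided chord-arc domain*, that is, a uniform domain with Ahlfors regular boundary. We assume that either $\Omega$ is bounded or $\partial\Omega$ is unbounded. It is *chord-arc* if it also has exterior corkscrews. The elliptic measure of $L_A$ is $\omega_A$.

We write $\rho\in\mathcal C$ if $\rho\ge0$ is measurable and
$$\int_{B(x,R)\cap\Omega}\rho^2\,\frac{dX}{\delta}\le CR^{d-1}\qquad(x\in\partial\Omega,\ R>0).$$
Two results are known.

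- The property $\omega_A\in A_\infty(\sigma)$ is stable under perturbations with $\sup_{B(X,\delta(X)/2)}|A_1-A_0|\in\mathcal C$ [FKP, CHMT].
- If $\delta|\nabla A|$ is bounded and belongs to $\mathcal C$ (the *DKP condition*), then $\omega_A\in A_\infty$ if and only if $\Omega$ is chord-arc, if and only if $\partial\Omega$ is uniformly rectifiable [KP, HMMTZ].

David, Gloria, Qi and Mayboroda [DGQM] proposed replacing pointwise closeness by closeness in the sense of homogenization, and carried out a case study. We prove the general statement.

For a ball $B$ of radius $r$, let $\operatorname{gap}(A_1,A_0;B)$ be the least $\eta$ with the following property: for every solution $u\in H^1(2B)$ of $L_{A_1}u=0$, there is a solution of $L_{A_0}v=0$ in $B$ with
$$[u-v]_B\le\eta\,r\,[\nabla u]_{2B}.$$
Put $B_X=B(X,\delta(X)/8)$.

**Theorem 2.** *Suppose that $\operatorname{gap}(A_1,A_0;B_X)\le\rho(X)$ for all $X\in\Omega$, with $\rho\in\mathcal C$. If $\omega_{A_0}\in A_\infty(\sigma)$, then $\omega_{A_1}\in A_\infty(\sigma)$, with quantitative bounds.*

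The energy estimate gives $\operatorname{gap}(A_1,A_0;B)\le C\sup_B|A_1-A_0|$. So Theorem 2 contains the stability theorem above, for which the square in $\mathcal C$ is already optimal [FKP].

Now partition $\Omega$ into coordinate cubes $I$ with side $\ell(I)\approx\operatorname{dist}(I,\partial\Omega)$. On $I$, let $A$ coincide with a measurable field of period $\varepsilon_I\ell(I)$, where $\varepsilon_I\le1$. Let $\hat A$ equal the homogenized matrix of that field on $I$. Put $\varepsilon(X)=\varepsilon_I$ on $I$, allowing $\varepsilon_I=0$ for constant fields.

**Theorem 3.** *Each of the following implies $\omega_A\in A_\infty(\sigma)$.*

*(a) $\omega_{\hat A}\in A_\infty(\sigma)$ and $\varepsilon^\beta\in\mathcal C$, where $\beta=\beta(d,\lambda)>0$.*

*(b) $\Omega$ is chord-arc, $\operatorname{osc}_{B(X,\delta(X)/2)}\hat A\in\mathcal C$, and $\varepsilon\in\mathcal C$.*

The theorem of [DGQM] treats symmetric fields in the half-space that are constant away from the boundary. It requires $\varepsilon_I\lesssim\ell(I)^a$ for a certain $a>3/2$, or for $a=1$ when $\hat A$ is constant. By (a), every $a>0$ suffices. By (b), when $\hat A$ is constant it suffices that $\varepsilon_I\lesssim|\log\ell(I)|^{-s}$ with $s>1/2$.

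**Theorem 4.** *Let $A$ be as in (1.1), with $\int_0^1\mu(t)^2dt/t<\infty$. Then $\omega_A\in A_\infty(\sigma)$ if and only if $\partial\Omega$ is uniformly rectifiable. In that case the $A_\infty$ constants are independent of $k_1,\dots,k_n$.*

### 1.3. Method

Our method resembles an idea of Arrieta and Villanueva-Pesqueira [AV] for thin domains. When the period varies and no change of variables straightens it, they cut the domain along an adapted partition and give each piece its own periodic cell.

We work quantitatively, with a cell that depends on both position and scale. On each Whitney ball we replace the solution by a solution of that ball's effective equation, and then glue the pieces. Neighbouring replacements are close in $L^2$ and solve nearly the same equation, so they are close in $H^1$. Weak closeness of operators thus produces a strongly small error term. No global corrector or convergence rate is needed.

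Implicit constants below never depend on the $k_i$.

## 2. Comparing operators at one scale

Let $d_1(A,A')$ be the least $\eta$ such that, whenever $u+L_Au=f=u'+L_{A'}u'$ with $u,u'\in H^1(\mathbb R^d)$ and $f\in L^2$,
$$\|u-u'\|_{L^2}+\|A\nabla u-A'\nabla u'\|_{H^{-1}}\le\eta\|f\|_{L^2},$$
and such that the same holds for the transposed fields. Set $d_r(A,A')=d_1(A(r\,\cdot),A'(r\,\cdot))$. This is a pseudometric, and $d_r(A,A')\lesssim\|A-A'\|_\infty\lesssim1$. Moreover,
$$d_s\approx d_r\quad\text{when }s\approx r.\tag{2.1}$$

To see (2.1), take $r=1$ and $u+s^2L_Au=f=u'+s^2L_{A'}u'$. Solve $w+L_Aw=u'+L_{A'}u'$. Then $(w,A\nabla w)$ is within $Cd_1\|f\|_{L^2}$ of $(u',A'\nabla u')$ in $L^2\times H^{-1}$. Since $(1+s^2L_A)(w-u)=(1-s^2)(w-u')$, also $\|w-u\|_{H^1}\lesssim d_1\|f\|_{L^2}$.

Write $B_r=B(0,r)$.

**Lemma 2.1.** *Let $L_Au=0$ and $|\nabla\tilde A|\lesssim1$ in $B_2$, and let $\zeta\in C_c^\infty(B_2)$. Suppose that*
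$$\Big|\int\zeta(A-\tilde A)\nabla u\cdot\nabla\varphi\Big|\le\eta\|\varphi\|_{H^2}\qquad\text{for all }\varphi\in H^2(\mathbb R^d).$$
*Then some $v$ with $\|u-v\|_{B_2}\lesssim\eta$ solves $L_{\tilde A}v=0$ in the interior of $\{\zeta=1\}$.*

*Proof.* Let $z\in H_0^1(B_2)$ solve $L_{\tilde A}z=-\operatorname{div}(\zeta(A-\tilde A)\nabla u)$, and put $v=u+z$. Test with the solution $\varphi\in H^2\cap H^1_0(B_2)$ of $L_{\tilde A^T}\varphi=z$, and extend $\varphi$ boundedly to $H^2(\mathbb R^d)$. This gives $\|z\|_{B_2}^2\lesssim\eta\|z\|_{B_2}$. ∎

**Lemma 2.2.** *Suppose $d_1(A,\bar A)+\|\nabla\bar A\|_\infty\le\eta\lesssim1$. Let $\tilde A$ satisfy $|\tilde A-\bar A|\lesssim\eta$ and $|\nabla\tilde A|\lesssim1$ on $B_2$.*

*(a) If $L_Au=0$ in $B_2$, $\zeta\in C_c^\infty(B_2)$ and $\varphi\in H^2(\mathbb R^d)$, then*
$$\Big|\int\zeta(A-\tilde A)\nabla u\cdot\nabla\varphi\Big|\lesssim\eta\,\|\zeta\|_{C^2}\|\nabla u\|_{B_2}\|\varphi\|_{H^2}.$$

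*(b) $\operatorname{gap}(A,\tilde A;B_1)+\operatorname{gap}(\tilde A,A;B_1)\lesssim\eta$.*

*(c) If $\bar A'$ satisfies the same hypothesis as $\bar A$, then $\|\bar A-\bar A'\|_\infty\lesssim\eta$.*

*Proof.* (a) We may assume that $\tilde A=\bar A$ and that $u$ has mean zero. Solve $w+L_{A^T}w=\varphi+L_{\bar A^T}\varphi$. Put $z=w-\varphi$ and $J=A^T\nabla w-\bar A^T\nabla\varphi$. Then $\operatorname{div}J=z$ and $\|z\|_{L^2}+\|J\|_{H^{-1}}\lesssim\eta\|\varphi\|_{H^2}$. Using $\int A\nabla u\cdot\nabla(\zeta z)=0$, the integral equals
$$\int\zeta\nabla u\cdot(J-A^T\nabla z)=-\int\zeta u\cdot z-\int(u\otimes\nabla\zeta)\cdot J+\int A\nabla u\cdot(z\otimes\nabla\zeta).$$
Each term has the required bound.

(b) The first bound follows from (a) and Lemma 2.1. For the second, let $L_{\tilde A}v=0$ in $B_2$, with $v$ of mean zero. Cut $v$ off to obtain $\varphi$ with $\varphi=v$ on $B_1$ and $\|\varphi\|_{H^2}\lesssim\|\nabla v\|_{B_2}$. Solve $w+L_Aw=\varphi+L_{\bar A}\varphi$. Then $\|w-v\|_{B_1}\lesssim\eta\|\nabla v\|_{B_2}$. In $B_1$ we have $L_Aw=\varphi-w+(L_{\bar A}-L_{\tilde A})\varphi$, which obeys the same bound in $H^{-1}(B_1)$. Subtract from $w$ the $H_0^1(B_1)$ solution with this right side.

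(c) Take $\varphi\in C_c^\infty$ with $\nabla\varphi=p$ on a given unit ball, where $|p|=1$. Solve $w+L_{\bar A'}w=\varphi+L_{\bar A}\varphi$. Since $d_1(\bar A,\bar A')\le2\eta$,
$$(\bar A'-\bar A)\nabla\varphi=(\bar A'\nabla w-\bar A\nabla\varphi)-\bar A'\nabla(w-\varphi)$$
is $O(\eta)$ in $H^{-1}$. Test against a bump function in the ball, where both fields oscillate by $O(\eta)$. ∎

Define
$$\alpha_A(r)=\inf_{\bar A}\big\{d_r(A,\bar A)+r\|\nabla\bar A\|_\infty\big\}\lesssim1.$$
The infimum is over Lipschitz fields, which are taken symmetric if $A$ is symmetric. For a fixed $\gamma\in(0,1/4]$, we use the majorant
$$\alpha(r)=\min(r,1/r)^\gamma+\sum_{j\in\mathbb Z}\alpha_A(2^j)\min(2^{-j}r,\,2^j/r)^\gamma.$$
By (2.1) and Young's inequality, $\alpha_A\lesssim\alpha\lesssim1$ and
$$\alpha(t)\le\max(t/s,s/t)^\gamma\alpha(s),\qquad\int_0^\infty\alpha^p\,\frac{dr}r\lesssim1+\sum_j\alpha_A(2^j)^p\quad(p=1,2).\tag{2.2}$$
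For each $r$, choose $\bar A_r$ with $d_r(A,\bar A_r)+r\|\nabla\bar A_r\|_\infty\lesssim\alpha(r)$.

In a domain $\Omega$, fix Whitney balls $W=B(X_W,r_W)$ with $r_W=\delta(X_W)/100$. Choose them so that the balls $\frac12W$ cover $\Omega$ and the balls $70W$ have bounded overlap. Let $\zeta_W\in C_c^\infty(W)$ be a nonnegative partition of unity with $|\nabla^i\zeta_W|\lesssim r_W^{-i}$. Put
$$\bar A_W=\bar A_{r_W}(X_W),\qquad\bar A_\Omega=\sum_W\zeta_W\bar A_W.$$
Lemma 2.2(c) and (2.1) give
$$|\bar A_\Omega(X)-\bar A_r(X)|\lesssim\alpha(r)\ \text{ if }r\approx\delta(X),\qquad|\nabla^i\bar A_\Omega|\lesssim\alpha(\delta)\delta^{-i}\ \ (i=1,2).\tag{2.3}$$

## 3. Only few scales are bad

For an $\varepsilon\mathbb Z^d$-periodic field $P$ and $p\in\mathbb R^{N\times d}$, let $\chi$ and $S$ be the usual mean-zero corrector and flux corrector [S2]. They satisfy
$$P(p+\nabla\chi)=\hat Pp+\operatorname{div}S.\tag{3.1}$$
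The tensor $S$ is skew in its two spatial indices, so $\operatorname{div}\operatorname{div}S=0$. Measure $\chi$ and $S$ in the norm $[\nabla\,\cdot\,]+\varepsilon^{-1}[\,\cdot\,]$ on a period cell. By the energy estimate, $(\chi,S,\hat Pp)$ is bounded and linear in $p$, and Lipschitz in $P\in L^\infty$.

**Lemma 3.1.** *Let $P(x,y)$ be continuous and $\varepsilon\mathbb Z^d$-periodic in $y$. Assume $|P(x,y)-P(x',y)|\le\kappa$ when $|x-x'|\le\varepsilon$. Let $A(x)=P(x,x)$, and let $\hat A(x)$ be the homogenized tensor of $P(x,\cdot)$. Then $d_r(A,\hat A)\lesssim\kappa+\varepsilon/r$.*

*Proof.* We may take $r=1$ and $\varepsilon,\kappa\le1$. Mollify $\hat A$ at scale $\varepsilon$ to get $\bar A$ with $\|\bar A-\hat A\|_\infty+\varepsilon\|\nabla\bar A\|_\infty\lesssim\kappa$. It suffices to bound $d_1(A,\bar A)$. Let $u+L_Au=f=v+L_{\bar A}v$ with $\|f\|_{L^2}=1$. Then $\|v\|_{H^1}\lesssim1$ and $\varepsilon\|\nabla^2v\|_{L^2}\lesssim\kappa+\varepsilon$.

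For $z\in\varepsilon\mathbb Z^d$, let $p_z$ be the mean of $\nabla v$ on the cell centred at $z$. Let $(\chi_z,S_z)$ solve (3.1) for $P(z,\cdot)$ and $p_z$. With a partition of unity $\zeta_z$ at scale $\varepsilon$, put $(\chi,S)=\sum_z\zeta_z(\chi_z,S_z)$. This pair is $O(\varepsilon)$ in $L^2$.

On the cell at $z$, the gradient of $(\chi,S)-(\chi_z,S_z)$ has averaged $L^2$ norm at most $C\sum_{z'}(\kappa|p_z|+|p_z-p_{z'}|)$, where $z'$ runs over the neighbouring cells. Therefore (3.1) and Poincaré's inequality show that
$$R=A\nabla(v+\chi)-\bar A\nabla v-\operatorname{div}S$$
satisfies $\|R\|_{L^2}\lesssim\kappa\|\nabla v\|_{L^2}+\varepsilon\|\nabla^2v\|_{L^2}\lesssim\kappa+\varepsilon$.

The function $w=v+\chi-u$ solves $w+L_Aw=\chi-\operatorname{div}R$, so $\|w\|_{H^1}\lesssim\kappa+\varepsilon$. Finally,
$$u-v=\chi-w,\qquad A\nabla u-\bar A\nabla v=R+\operatorname{div}S-A\nabla w.$$
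The transposed fields are treated in the same way. ∎

The next proof iterates the reperiodization of Niu and Zhuge [NZ]. For Hölder $F$, summability of a related modulus was proved by a different method in [NWXZ].

**Proposition 3.2.** *For $A$ as in (1.1) and $p=1,2$,*
$$\sum_{j\in\mathbb Z}\alpha_A(2^j)^p\lesssim1+\int_0^1\mu(t)^p\,\frac{dt}t.$$

*Proof.* Assume the integral is finite, and fix an integer $Q\ge2$. We claim that
$$\alpha_A(r)\lesssim\mu(1/Q)+1/Q\tag{3.2}$$
outside at most $n$ intervals of the form $(s,Q^{n+1}s)$.

We argue by induction on $n$. Constant fields are trivial, so assume $|k_n|=\max_i|k_i|>0$. If $r|k_n|\le1/Q$, mollifying $A$ at scale $r$ gives (3.2).

By Dirichlet's approximation theorem, there are integers $1\le q\le Q^{n-1}$ and $p_i$ with $\big|qk_i/|k_n|-p_i\big|\le1/Q$ for $i<n$. Put $\varepsilon=q/|k_n|$ and $k_i'=k_i-p_i/\varepsilon$, so that $\varepsilon|k_i'|\le1/Q$. Then $A(x)=P(x,x)$, where
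$$P(x,y)=F\big(k_1'x+p_1y/\varepsilon,\ \dots,\ k_{n-1}'x+p_{n-1}y/\varepsilon,\ k_ny\big).$$
Lemma 3.1 applies with $\kappa=\mu(1/Q)$. The field $\hat A$ does not depend on $r$. It has the form (1.1) with $n-1$ frequencies and modulus $C\mu$, and it is symmetric if $F$ is.

If $r|k_n|\ge Q^n$, then $\varepsilon/r\le1/Q$, and so
$$\alpha_A(r)\le\alpha_{\hat A}(r)+C\big(\mu(1/Q)+1/Q\big).$$
Only the interval $Q^{-1}<r|k_n|<Q^n$ has been lost. This proves the claim.

Take $Q=2^i$. At most $Ci$ of the numbers $\alpha_A(2^j)$ exceed $C(\mu(2^{-i})+2^{-i})$. Summing these numbers in decreasing order proves the proposition. ∎

## 4. The Rellich estimate

In Sections 4 and 5, $\Omega$ is as in Theorem 1. About $A$ we use only that it is symmetric and that $\sum_j\alpha_A(2^j)\lesssim1$.

Choose a smooth, compactly supported vector field $\xi$ that is uniformly transversal to $\partial\Omega$ and points inward. Let $\Phi_t$ be its flow. In flow-box coordinates, $\partial\Omega$ is locally a Lipschitz graph (see [HMT]). Hence, for some $T\le1/4$, the map $(x,t)\mapsto\Phi_t(x)$ is bi-Lipschitz from $\partial\Omega\times[0,4T]$ onto a collar in $\overline\Omega$, and $\delta\approx t$ there.

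We use these coordinates and write $|V|_t=\|V(\cdot,t)\|_{\partial\Omega}$. Put $\Omega_s=\{0<t<s\}$ for $s\le4T$, and $\Omega_s=\Omega$ for $s>4T$. Note that $\Phi_h(\Omega)=\Omega\setminus\overline{\Omega_h}$ for $h\le T$.

Let $u\in H^1(\Omega)$ solve $L_Au=0$, with trace $f$ of mean zero and conormal derivative $g$. Let $D$ be either $\|g\|_{\partial\Omega}$ (the *Neumann case*) or $\|\nabla_{\tan}f\|_{\partial\Omega}$ (the *Dirichlet case*), and assume $D<\infty$. In both cases $\|\nabla u\|_\Omega\lesssim D$. Set
$$I(s)=\int_{\Omega_s}|\nabla u|^2,\qquad E(t)^2=D^2+\sup_{s\ge t}\frac{I(s)}s.$$
The function $E$ is finite and nonincreasing, and $E(t)\le\sqrt2\,E(2t)$.

**Proposition 4.1.** *$E(t)\lesssim D$ for all $t>0$.*

*Proof.* Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the Dirichlet case put $\tilde f(x,t)=\vartheta(t/T)f(x)$, so that $|\nabla\tilde f|_t\lesssim D$. Let $0<h\le T/2$.

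**Step 1: hole filling.** In the Neumann case, test the equation with $(u(x,t)-u(x,2h-t))\mathbf 1_{t<h}$. Its trace has norm $\lesssim(hI(2h))^{1/2}$. In the Dirichlet case, test with $\vartheta(t/h)(u-\tilde f)$, and use $\|u-\tilde f\|_{\Omega_{2h}}\lesssim hI(2h)^{1/2}$. Both tests give
$$I(h)\lesssim I(2h)^{1/2}\big((I(2h)-I(h))^{1/2}+h^{1/2}D\big).$$
By Young's inequality, $I(h)\le\frac12I(2h)+C(I(2h)-I(h))+ChD^2$. Thus $I(h)\le\theta I(2h)+hD^2$ with $\theta<1$. Iterating, we find $\gamma\in(0,1/4]$ such that
$$E(t)\lesssim(h/t)^{1/2-\gamma}E(h)\qquad(t\le h).\tag{4.1}$$

Use this $\gamma$ in the definition of $\alpha$. Define
$$\alpha_h(t)=\begin{cases}(h/t)^\gamma\alpha(h),&t\le h,\\ h\alpha(t)/t,&t\ge h,\end{cases}\qquad\mathcal E(h)=hDE(h)+h\int_h^1\alpha E^2\,\frac{dt}t.$$
By (2.2), for $t\le1$,
$$h+\alpha(t)\min(1,h/t)+\int_t^{t+h}\alpha(s)\frac{ds}s\lesssim\alpha_h(t).\tag{4.2}$$
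By (4.1), $\int_0^h\alpha_hE^2\,dt\lesssim h\alpha(h)E(h)^2\lesssim h\int_h^{2h}\alpha E^2\,dt/t$. Hence
$$\int_0^1\alpha_hE^2\,dt\lesssim\mathcal E(h),\qquad D\int_0^hE\,dt\lesssim\mathcal E(h).\tag{4.3}$$

**Step 2: gluing the local effective solutions.** Write $\bar A=\bar A_\Omega$ and $m(X)=[\nabla u]_{B(X,\delta(X)/2)}$. By Fubini's theorem, $|m|_t\lesssim E(t)$.

Lemma 2.2(b) gives solutions of $L_{\bar A_W}v_W=0$ in $2W$ with $[u-v_W]_{2W}\lesssim r_W\alpha(r_W)[\nabla u]_{4W}$. Put
$$U=\sum_W\zeta_Wv_W,\qquad H=L_{\bar A}U.$$
The function $U$ is smooth in $\Omega$. The series $U-u=\sum\zeta_W(v_W-u)$ converges in $H^1_0(\Omega)$, and $\|\nabla U\|_\Omega\lesssim D$. Moreover,
$$\|U-u\|_W\lesssim r_W\alpha(r_W)\|m\|_W.\tag{4.4}$$

If $W$ meets $W'$, then $|\bar A_W-\bar A_{W'}|\lesssim\alpha(r_W)$, and on $2W\cap2W'$
$$L_{\bar A_W}(v_W-v_{W'})=\operatorname{div}\big((\bar A_W-\bar A_{W'})\nabla v_{W'}\big).$$
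Interior estimates for constant coefficients therefore give $|\nabla^i(U-v_W)|\lesssim\alpha(\delta)\delta^{1-i}m$ on $W$, for $i\le3$. On $W$ we also have $H=L_{\bar A}(U-v_W)-\operatorname{div}((\bar A-\bar A_W)\nabla v_W)$. With (2.3), this yields
$$|\nabla^iU|_t\lesssim t^{1-i}E(t)\ \ (i=1,2,3),\qquad|\nabla H|_t\lesssim t^{-2}\alpha(t)E(t).\tag{4.5}$$

**Step 3: translation.** We compare $U$ with its translate, in the spirit of Savaré [Sa]. Put
$$\tau V=V\circ\Phi_h,\qquad Z=\tau U-U=\int_0^h(\xi\cdot\nabla U)\circ\Phi_s\,ds,\qquad a(V,V')=\int_\Omega\bar A\nabla V\cdot\nabla V'.$$
Note that $\|\Phi_h-\mathrm{id}\|_{C^2}\lesssim h$. At each level $t\le3T$, estimates (2.3), (4.2) and (4.5) give
$$h+|\bar A-\tau\bar A|+t|\nabla\bar A-\tau\nabla\bar A|\lesssim\alpha_h(t),\qquad|H-\tau H|_t\lesssim\alpha_h(t)E(t)/t,\tag{4.6}$$
$$|\nabla Z|_t+t|\nabla^2Z|_t\lesssim\min(1,h/t)E(t).\tag{4.7}$$
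Outside $\Omega_{3T}$, the derivatives of $\bar A$ are $O(1)$ and those of $U$ are $O(D)$. That region contributes $O(hD^2)=O(\mathcal E(h))$ to each error term below.

Let $V,V'\in\{U,\tilde f\}$. Change variables in the part of $a(V,V')$ over $\Phi_h(\Omega)$. By (4.6) and (4.3),
$$\Big|a(V,V')-a(\tau V,\tau V')-\int_{\Omega_h}\bar A\nabla V\cdot\nabla V'\Big|\lesssim\int_\Omega(h+|\bar A-\tau\bar A|)\,|\tau\nabla V|\,|\tau\nabla V'|\lesssim\mathcal E(h).\tag{4.8}$$
By symmetry, $a(U,U)-a(\tau U,\tau U)=-2a(U,Z)-a(Z,Z)\le2|a(U,Z)|$. Thus
$$\int_{\Omega_h}|\nabla U|^2\lesssim|a(U,Z)|+\mathcal E(h).\tag{4.9}$$
We now show that $|a(U,Z)|\lesssim\mathcal E(h)$ in both cases.

**Step 4: the Neumann case.** We have
$$a(U,Z)=\int_{\partial\Omega}g\cdot Z\,d\sigma+\sum_W\int\zeta_W\big(\bar A\nabla(U-u)+(\bar A-A)\nabla u\big)\cdot\nabla Z.$$
The boundary term is $\lesssim D\int_0^hE\,dt\lesssim\mathcal E(h)$.

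In the term indexed by $W$, integrate the first summand by parts and use (4.4). For the second summand, use Lemma 2.2(a) at scale $r_W$, with $\varphi$ an $H^2$ extension from $W$ of $Z$ minus its mean. The term is then
$$\lesssim\alpha(r_W)\|m\|_W\big(\|\nabla Z\|_W+r_W\|\nabla^2Z\|_W\big).$$
By Cauchy–Schwarz and (4.7), the balls with $r_W\approx t$ contribute $\lesssim t\alpha(t)\min(1,h/t)E(t)^2$. Summing over dyadic $t$ gives $O(\mathcal E(h))$, by (4.2) and (4.3).

**Step 5: the Dirichlet case.** Write
$$a(U,Z)=a(\tau U,\tilde f-\tau\tilde f)+\big(a(\tau U,\tau\tilde f)-a(U,\tilde f)\big)+a(Z,U-\tilde f).$$
The first term is $O(hD^2)$, since $\|\tilde f-\tau\tilde f\|_{H^1(\Omega)}\lesssim hD$. The second is $O(\mathcal E(h))$ by (4.8) and (4.3).

For the third, note that $U-\tilde f\in H_0^1(\Omega)$ and $\delta|L_{\bar A}Z|\lesssim|\nabla Z|+\delta|\nabla^2Z|\in L^2(\Omega)$. Hardy's inequality then justifies
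$$a(Z,U-\tilde f)=\int_\Omega L_{\bar A}Z\cdot(U-\tilde f).$$
The chain rule gives
$$|L_{\bar A}(\tau U)-\tau H|\lesssim(h+|\bar A-\tau\bar A|)\,|\tau\nabla^2U|+(h+h|\nabla\bar A|+|\nabla\bar A-\tau\nabla\bar A|)\,|\tau\nabla U|.$$
Hence $|L_{\bar A}Z|_t\lesssim\alpha_h(t)E(t)/t$, by (4.5) and (4.6). Also $|U-\tilde f|_t\lesssim\int_0^tE\lesssim tE(t)$, by (4.1). So the third term is $O(\mathcal E(h))$ by (4.3).

**Step 6: conclusion.** Caccioppoli's inequality, Poincaré's inequality and (4.4) give
$$\|\nabla u\|_{W/2}\lesssim\|\nabla U\|_W+\alpha(r_W)\|m\|_W.$$
Square and sum over $W\subset\Omega_h$. The corresponding half-balls cover $\Omega_{ch}$ for some $c\in(0,1)$. By (4.9) and Steps 4 and 5,
$$I(ch)\lesssim\mathcal E(h)+\int_0^h\alpha^2E^2\,dt\lesssim\mathcal E(h).$$
The ratio $\mathcal E(h)/h$ is nonincreasing, and $I(s)/s\lesssim D^2$ for $s\ge cT/2$. Therefore $E(h)^2\lesssim\mathcal E(h)/h$. After absorbing $DE(h)$,
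$$E(h)^2\le CD^2+C\int_h^1\alpha(t)E(t)^2\,\frac{dt}t.$$
Gronwall's lemma and (2.2) finish the proof. ∎

**Corollary 4.2.** *In both cases, $\|\nabla_{\tan}f\|_{\partial\Omega}+\|g\|_{\partial\Omega}\lesssim D$.*

*Proof.* The averages $h^{-1}\int_0^hu(\cdot,t)\,dt$ converge to $f$ in $L^2(\partial\Omega)$, and their tangential gradients are $O(D)$ in $L^2$. For Lipschitz $\varphi$ on $\partial\Omega$,
$$|\langle g,\varphi\rangle|=\Big|\int_\Omega A\nabla u\cdot\nabla\big(\varphi(x)(1-t/h)_+\big)\Big|\lesssim D\big(\|\varphi\|_{\partial\Omega}+h\|\nabla_{\tan}\varphi\|_{\partial\Omega}\big).$$
Let $h\to0$. ∎

## 5. Proof of Theorem 1

### 5.1. The interior estimate

Every solution in a ball $2B$ satisfies
$$\|\nabla u\|_{L^\infty(B)}\lesssim[\nabla u]_{2B}.\tag{5.1}$$
This follows from the standard iteration [AS, NWXZ], which we recall. Let $\ell_r$ be the best affine approximation of $u$ in $L^2(B_r)$. Put $e(r)=r^{-1}[u-\ell_r]_{B_r}$ and $p(r)=|\nabla\ell_r|$. Use Caccioppoli's inequality and Lemma 2.2(b) with $\tilde A$ constant. For a small fixed $\theta$, they give
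$$e(\theta r)\le\tfrac12e(r)+C\alpha(r)(e(r)+p(r)),\qquad p(\theta r)\le p(r)+C_1e(r).$$
So $p+2C_1e$ grows by a factor at most $1+C\alpha(r)$ at each step. The product of these factors is bounded by (2.2), which proves (5.1).

### 5.2. The bound for $\mathcal N(\nabla u)$

Fix $q\in(2(d-1)/d,\,2)$ and $x\in\partial\Omega$. Let $M$ be the Hardy–Littlewood maximal operator on $\partial\Omega$. In this subsection balls are centred at $x$. Put
$$b=M(|\nabla_{\tan}f|^q+|g|^q)(x)^{1/q},\qquad e(r)=r^{-d/2}\|\nabla u\|_{B_r\cap\Omega}.$$

Let $r\le r_0$, with $r_0$ small. By the boundary embedding $W^{1,q}\subset H^{1/2}$, $u$ extends to $\tilde u\in H^1(B_r)$ with $\|\nabla\tilde u\|_{B_r\setminus\Omega}\lesssim r^{d/2}b$. Since also $L^q\subset H^{-1/2}$, we have
$$\Big|\int A\nabla\tilde u\cdot\nabla\varphi\Big|\lesssim r^{d/2}b\,\|\nabla\varphi\|_{B_r}\qquad(\varphi\in H^1_0(B_r)).$$
Hence there is a solution of $L_Aw=0$ in the whole ball $B_r$ with $[\nabla(w-\tilde u)]_{B_r}\lesssim b$.

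By Lemma 2.2(b), approximate $w$ in $B_{r/2}$ by a solution of a constant-coefficient system. Let $\ell$ be the first-order Taylor polynomial of that solution at $x$. For $\theta\le1/8$,
$$J:=(\theta r)^{-1}[w-\ell]_{B_{2\theta r}}\le(C\theta+C_\theta\alpha(r))(e(r)+b).$$
The set $B_{\theta r}\setminus\Omega$ contains a ball of radius $c\theta r$, on which $[\nabla w]\le C_\theta b$. Poincaré's inequality on that ball gives $|\nabla\ell|\le CJ+C_\theta b$. Caccioppoli's inequality for $w$ then gives $e(\theta r)\le CJ+C_\theta b$. For a small fixed $\theta$, we obtain
$$e(\theta r)\le\tfrac12(1+C\alpha(r))\,e(r)+Cb.$$

Iterating and using (2.2), $\sup_{r\le r_0}e(r)\lesssim b+D$. With (5.1), this gives
$$\mathcal N(\nabla u)\lesssim M(|\nabla_{\tan}f|^q+|g|^q)^{1/q}+D.$$
Since $M$ is bounded on $L^{2/q}$, Corollary 4.2 gives the second estimate of Theorem 1.

### 5.3. The bound for $\mathcal N(u)$

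Let $u\in H^1(\Omega)$ be any solution, with trace $f$ and conormal derivative $g$. For $\varphi\in H^1(\partial\Omega)$, let $u_\varphi$ be the solution with trace $\varphi$. By symmetry and Corollary 4.2,
$$|\langle g,\varphi\rangle|=|\langle\partial_\nu u_\varphi,f\rangle|\lesssim\|f\|_{\partial\Omega}\|\nabla_{\tan}\varphi\|_{\partial\Omega}.$$
So $\langle g,\varphi\rangle=\int Y\cdot\nabla_{\tan}\varphi\,d\sigma$ for some $Y$ with $\|Y\|_{\partial\Omega}\lesssim\|f\|_{\partial\Omega}$.

Let $X$ lie in the nontangential region at $x$. Put $r=\delta(X)$ and $B=B(X,r/2)$. Choose an exterior ball $B^*\subset B(x,Cr)$ whose radius and distance to $\partial\Omega$ are comparable to $r$. Take any $\psi\in L^2(B)$ of norm $r^{-d/2}$. Extend it by a constant on $B^*$ and by zero elsewhere, so that $\int\psi=0$. By Lax–Milgram, there is a solution of $L_Aw=\psi$ in $\mathbb R^d$ with $\|\nabla w\|_{L^2}\lesssim r^{1-d/2}$.

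We claim that, near each $y\in\partial\Omega$,
$$|\nabla w|\lesssim r(r+|y-x|)^{-d}.\tag{5.2}$$
If $R=|y-x|\lesssim r$, this follows from (5.1). If $R\gg r$, let $z$ be the finite-energy solution of $L_Az=\operatorname{div}k$, where $k$ is supported in $B(y,R/4)$. By (5.1),
$$\Big|\int\nabla w\cdot k\Big|=\Big|\int\psi\cdot z\Big|\lesssim r\|\nabla z\|_{L^\infty(B(x,R/4))}\lesssim rR^{-d/2}\|k\|_{L^2}.$$
Thus $[\nabla w]_{B(y,R/4)}\lesssim rR^{-d}$, and (5.1) gives (5.2).

The bound (5.2) passes to $\nabla_{\tan}w$. It also passes to $\partial_\nu w$, by the test functions of Corollary 4.2. Green's identity now gives
$$\Big|\int_B\psi\cdot u\Big|=\Big|\int_{\partial\Omega}(Y\cdot\nabla_{\tan}w-f\cdot\partial_\nu w)\,d\sigma\Big|\lesssim M(|Y|+|f|)(x).$$
Taking the supremum over $\psi$ bounds $[u]_B$. By (5.1) and Caccioppoli's inequality, $|u(X)|\lesssim[u]_B$. Hence $\mathcal N(u)\lesssim M(|Y|+|f|)$. Together with Proposition 3.2, this proves Theorem 1. ∎

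## 6. Proof of Theorem 2

We use two facts from [CHMT].

**(F1)** (Theorem 1.1 there.) We have $\omega_A\in A_\infty(\sigma)$, quantitatively, if $\delta|\nabla u|\in\mathcal C$ uniformly over all solutions with $|u|\le1$.

**(F2)** (Section 2 there.) Let $x\in\partial\Omega$, and let $X_0$ be a corkscrew point for $B(x,KR)$, with $K$ large. Then $\omega_A^{X_0}$ is doubling on $B(x,R)\cap\partial\Omega$. In $B(x,R)\cap\Omega$, the Green function $G=G(X_0,\cdot)$ solves $L_{A^T}G=0$ and satisfies
$$G(Y)\approx\delta(Y)^{2-d}\,\omega_A^{X_0}\big(B(\hat y,\delta(Y))\big),$$
where $\hat y$ is a boundary point nearest to $Y$.

Fix a system of dyadic cubes on $\partial\Omega$. We need the following standard lemma of John–Strömberg type.

**Lemma 6.1.** *Let $\nu,\nu'$ be measures on a dyadic cube $Q_0$, and let $\theta\in(0,1)$. Suppose that $\nu(E)\le\theta\nu(Q)$ implies $\nu'(E)\le(1-\theta)\nu'(Q)$, whenever $E\subset Q\subset Q_0$. Let $a_Q\ge0$ satisfy $\sum_{Q'\subset Q}a_{Q'}\nu(Q')\le\nu(Q)$ for all $Q\subset Q_0$. Then $\sum_{Q'\subset Q}a_{Q'}\nu'(Q')\le C_\theta\nu'(Q)$ for all $Q\subset Q_0$.*

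*Proof.* Put $s_Q=\sum_{Q'\subset Q}a_{Q'}\mathbf 1_{Q'}$. By Chebyshev's inequality and the hypothesis, $\nu'\{s_Q>1/\theta\}\le(1-\theta)\nu'(Q)$. This set is the disjoint union of the maximal cubes $Q''$ with $\sum_{Q''\subset Q'\subset Q}a_{Q'}>1/\theta$. On each of them, $s_Q\le1/\theta+s_{Q''}$. By induction, $\nu'\{s_Q>j/\theta\}\le(1-\theta)^j\nu'(Q)$. Now integrate. ∎

**Gluing.** Let $L_{A_1}u=0$ with $|u|\le1$. Since gaps are bounded, we may assume $\rho\lesssim1$. Put
$$o_W=r_W[\nabla u]_{30W}\lesssim1,\qquad\rho_W=[\rho]_W.$$
Choose $X\in W$ with $\rho(X)\le\rho_W$. Then $2W\subset B_X$ and $2B_X\subset30W$. So there is a solution of $L_{A_0}v_W=0$ in $2W$ with $[u-v_W]_{2W}\lesssim\rho_Wo_W$. By local boundedness, $|v_W|\lesssim1$ on $W$.

Put $U=\sum\zeta_Wv_W$. The difference $v_W-v_{W'}$ is an $L_{A_0}$-solution on $2W\cap2W'$. Caccioppoli's inequality therefore gives
$$|U|+r_W[\nabla U]_W\lesssim1,\qquad r_W[\nabla(U-v_W)]_W\lesssim\sum_{W'\cap W\ne\emptyset}\rho_{W'}o_{W'}.\tag{6.1}$$
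Caccioppoli's inequality for $u$ and Poincaré's inequality for $U$ on $60W$ give
$$o_W^2\lesssim\sum_{W'\cap60W\ne\emptyset}\big(r_{W'}^2[\nabla U]_{W'}^2+\rho_{W'}^2\big).\tag{6.2}$$

**Reduction.** Assign to $W$ a dyadic cube $Q_W$ of size $\approx r_W$ containing a boundary point nearest to $X_W$. Each cube is used boundedly many times. By (F1), it suffices to show
$$\sum_{Q_W\subset Q_0}o_W^2\,\sigma(Q_W)\lesssim\sigma(Q_0)$$
for all cubes $Q_0$ that are small compared with $\operatorname{diam}\partial\Omega$. The boundedly many remaining Whitney balls are handled by $o_W\lesssim1$.

Fix $Q_0$. Let $\omega$ and $G$ be given by (F2) for $A_0$, on a large fixed dilate of $Q_0$. Put $\omega_W=\omega(Q_W)$, so that $G\approx r_W^{2-d}\omega_W$ on $70W$. Since $\omega\in A_\infty(\sigma)$ there, Lemma 6.1 applies to $\sigma$ and $\omega$ in either order. It therefore suffices to prove
$$\sum_{Q_W\subset Q}o_W^2\,\omega_W\lesssim\omega(Q)\qquad(Q\subset Q_0).\tag{6.3}$$
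All sums below run over balls $W$ within distance $C\ell(Q)$ of $Q$. By $\rho\in\mathcal C$, Lemma 6.1 and doubling,
$$\sum\rho_W^2\,\omega_W\lesssim\omega(Q).\tag{6.4}$$

**Integration by parts.** We adapt the Green function argument of [CHMT]. Take a cutoff at scale $\ell(Q)$ that equals $1$ on every $W$ with $Q_W\subset Q$. Let $\Psi$ be its product with $\min(1,(\delta/s-1)_+)$, where $s>0$ is small. Put
$$\Psi_W=\Psi(X_W),\qquad c_W=r_W\|\nabla\Psi\|_{L^\infty(70W)},\qquad\mathcal S=\sum o_W^2\Psi_W\omega_W<\infty.$$
Then $|\Psi-\Psi_W|\lesssim c_W$ on $70W$, and $c_W\lesssim r_W/\ell(Q)+\mathbf 1_{r_W\approx s}$. Each generation of balls has $\sum\omega_W\lesssim\omega(Q)$. Hence
$$\sum c_W\omega_W\lesssim\omega(Q).\tag{6.5}$$
From (6.1), (6.2), (6.4) and (6.5),
$$\mathcal S\lesssim\int|\nabla U|^2G\Psi+\omega(Q).\tag{6.6}$$

Since $\int A_0\nabla(U^2\Psi)\cdot\nabla G=0$, we have
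$$\int G\Psi\,A_0\nabla U\cdot\nabla U=\int A_0\nabla U\cdot\nabla(UG\Psi)-\int UG\,A_0\nabla U\cdot\nabla\Psi+\frac12\int U^2A_0\nabla\Psi\cdot\nabla G.$$
By (6.1) and Caccioppoli's inequality for $G$, the last two terms are $\lesssim\sum c_W\omega_W\lesssim\omega(Q)$.

Because $v_W$ is a solution, the first term on the right equals
$$\sum_W\int A_0\nabla(U-v_W)\cdot\nabla(\zeta_WUG\Psi).$$
By (6.1), this is
$$\lesssim\sum_W\ \sum_{W'\cap W\ne\emptyset}\rho_{W'}o_{W'}(\Psi_{W'}+c_W)\,\omega_W\lesssim(\omega(Q)\,\mathcal S)^{1/2}+\omega(Q).$$
The last step uses Cauchy–Schwarz, (6.4) and (6.5).

Inserting these bounds in (6.6) gives $\mathcal S\lesssim\omega(Q)$. Letting $s\to0$ proves (6.3). ∎

## 7. Proofs of Theorems 3 and 4

### Proof of Theorem 4

By (2.3) and Lemma 2.2(b),
$$\operatorname{gap}(A,\bar A_\Omega;B_X)+\operatorname{gap}(\bar A_\Omega,A;B_X)+\delta(X)|\nabla\bar A_\Omega(X)|\lesssim\alpha(\delta(X)).$$
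Ahlfors regularity gives $|\{\delta\approx t\}\cap B(x,R)|\lesssim tR^{d-1}$. So Proposition 3.2 and (2.2), with $p=2$, show that $\alpha(\delta)\in\mathcal C$ uniformly in the $k_i$.

By Theorem 2, $\omega_A\in A_\infty$ if and only if $\omega_{\bar A_\Omega}\in A_\infty$. The field $\bar A_\Omega$ satisfies the DKP condition, so the theorem of [HMMTZ] quoted in Section 1.2 applies. ∎

### Proof of Theorem 3

Rescale $B_X$ to $B_1$. Boundedly many cubes $I$ meet $B_2$, and they have size $\approx1$. Let $\epsilon=\epsilon(X)$ be the largest of their rescaled periods. The Carleson hypotheses on $\varepsilon$ pass to $\epsilon$. When bounding the gap, we may assume that $\epsilon$ is small. Let $L_Au=0$ in $B_2$, with $\|\nabla u\|_{B_2}=1$.

Let $\chi_I^j,S_I^j$ solve (3.1) for the field on $I$ and $p=e_j$. As the equation is scalar, they are $O(\epsilon)$ in $L^\infty$, by the De Giorgi–Nash theorem and the standard bound for flux correctors [S2].

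For cutoffs $\zeta_I\in C_c^\infty(I)$ and a function $v$, put $w=v+\sum_{I,j}\zeta_I\chi_I^j\partial_jv$. By (3.1),
$$L_Aw=L_{\hat A}v-\operatorname{div}R,\qquad R=\Big(1-\sum_I\zeta_I\Big)(A-\hat A)\nabla v+\sum_{I,j}(\chi_I^jA-S_I^j)\nabla(\zeta_I\partial_jv).\tag{7.1}$$

**(a)** This local computation follows [DGQM]. Solve $L_{\hat A}v=0$ in $B_{3/2}$ with boundary values $u$. Meyers' interior and global estimates give $\|\nabla v\|_{L^p(B_{3/2})}\lesssim1$ for some $p>2$.

Put $s=\epsilon^{1/2}$. Take $\zeta_I$ supported in $I\cap B_{3/2}$, with $|\nabla\zeta_I|\lesssim1/s$. Let it vanish within distance $s$ of the boundary of that set, and equal $1$ beyond distance $2s$. Since $\hat A$ is constant on $I$, we have $\|\zeta_I\nabla^2v\|_{L^2}\lesssim1/s$. Thus
$$\|R\|_{B_{3/2}}\lesssim s^{1/2-1/p}+\epsilon/s\lesssim\epsilon^\beta,\qquad\beta=\tfrac14-\tfrac1{2p}.$$
As $w-u\in H_0^1(B_{3/2})$, the energy estimate gives $\|u-v\|_{B_1}\lesssim\epsilon^\beta$. So $\operatorname{gap}(A,\hat A;B_X)\lesssim\epsilon^\beta$, and Theorem 2 applies.

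**(b)** Let $\kappa=\operatorname{osc}_{B(X,\delta(X)/2)}\hat A$. On $\Omega$ define $\bar A=\sum_W\zeta_W|W|^{-1}\int_W\hat A$. Then $|\bar A-\hat A|+\delta|\nabla\bar A|\lesssim\kappa$ on $2B_X$. Hence $\bar A$ satisfies the DKP condition, and $\omega_{\bar A}\in A_\infty$. By Theorem 2, it suffices to prove
$$\operatorname{gap}(A,\bar A;B_X)\lesssim\epsilon+\kappa.\tag{7.2}$$

Let $\Sigma$ be the $\epsilon$-neighbourhood in $B_2$ of the faces of the cubes. Take $\zeta_I=1$ on $(I\cap B_2)\setminus\Sigma$, with $|\nabla\zeta_I|\lesssim1/\epsilon$. For $\psi\in H_0^1(I\cap B_2)$, use (3.1) for the transposed field, the skew symmetry of $S$, and the equation for $u$. They give
$$\Big|\int\psi\,(A-\hat A)\nabla u\cdot e_j\Big|\lesssim\epsilon\int|\nabla u||\nabla\psi|.$$
Apply this with $\psi=\zeta_I\zeta\,\partial_j\varphi$, where $\zeta\in C_c^\infty(B_2)$ is a fixed cutoff. The trace inequality gives $\|\nabla\varphi\|_\Sigma\lesssim\epsilon^{1/2}\|\varphi\|_{H^2}$. So, for $\tilde A=\bar A$ or $\tilde A=\bar A(X)$,
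$$\Big|\int\zeta(A-\tilde A)\nabla u\cdot\nabla\varphi\Big|\lesssim\big(\epsilon+\kappa+\epsilon^{1/2}\|\nabla u\|_{\Sigma\cap\operatorname{supp}\zeta}\big)\|\varphi\|_{H^2}.\tag{7.3}$$

We use (7.3) twice. First take $\tilde A=\bar A(X)$ and $\zeta=1$ on $B_{7/4}$. Lemma 2.1 gives a solution $v$ of a constant-coefficient equation in $B_{7/4}$, with $\|u-v\|_{B_2}\lesssim\epsilon^{1/2}+\kappa$. Its first and second derivatives are $O(1)$ on $B_{5/3}$.

Form $w$ from this $v$. By (7.1), $L_Aw$ is $O(\epsilon^{1/2}+\kappa)$ in $H^{-1}(B_{5/3})$. Caccioppoli's inequality gives $\|\nabla(u-w)\|_{B_{3/2}}\lesssim\epsilon^{1/2}+\kappa$. The period cells meeting $\Sigma$ have total volume $O(\epsilon)$, so $\|\nabla w\|_{\Sigma\cap B_{3/2}}\lesssim\epsilon^{1/2}$. Therefore
$$\|\nabla u\|_{\Sigma\cap B_{3/2}}\lesssim\epsilon^{1/2}+\kappa.$$

Now take $\tilde A=\bar A$ and $\zeta\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_1$. The factor in parentheses in (7.3) is then $O(\epsilon+\kappa)$. Lemma 2.1 gives (7.2). ∎
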